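\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{On sums of five, six and seven cubes of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P32, 11P05, 11P55.}
\keywords{Waring--Goldbach problem, exceptional sets, circle method.}

\begin{abstract}
Let $E_s(N)$ count the integers up to $N$ that satisfy the necessary congruence conditions but are not sums of $s$ cubes of primes. We prove that $E_5(N)\ll N^{5/6}$, $E_6(N)\ll N^{2/3}$ and $E_7(N)\ll N^{1/3}$, each with a small power to spare. The previous exponents, due to Zhao, were $11/12$, $3/4$ and $1/2$. The proof also gives $E_4(N)\ll N^{1-1/2000}$.
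\end{abstract}

\maketitle

\section{Introduction}

For $s\ge4$, let $\mathcal A_s$ be the set of positive integers congruent modulo $126$ to a sum of $s$ cubes of integers coprime to $126$. Thus $n\in\mathcal A_s$ when $n\equiv s\pmod 2$ and
\begin{align*}
&n\not\equiv\pm1,\pm3 \pmod 9,\quad n\not\equiv\pm1\pmod 7 &&(s=4),\\
&n\not\equiv0,\pm2 \pmod 9,\quad n\not\equiv0\pmod 7 &&(s=5),\\
&n\not\equiv\pm1\pmod 9 &&(s=6),\\
&n\not\equiv0\pmod 9 &&(s=7),
\end{align*}
with no further condition for $s\ge8$. Let $\mathcal E_s$ consist of those $n\in\mathcal A_s$ that are not sums of $s$ cubes of primes, and put $E_s(N)=|\mathcal E_s\cap[1,N]|$. One expects $\mathcal E_s$ to be finite for every $s\ge4$. Hua \cite{Hua} proved this for $s\ge9$, and he showed that $E_s(N)=o(N)$ for $s\ge5$.

Ren \cite{Ren1} obtained a power saving for five cubes. The estimates for $5\le s\le8$ were then sharpened by Wooley \cite{Wooley}, by Kumchev \cite{Kumchev}, and by Kawada and Wooley \cite{KW}. The best bounds known to us for five, six and seven cubes are those of Zhao \cite{Zhao}:
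\begin{equation}\label{zhao}
E_5(N)\ll N^{11/12+\epsilon},\qquad E_6(N)\ll N^{3/4+\epsilon},\qquad E_7(N)\ll N^{1/2+\epsilon}.
\end{equation}
For four cubes, it was long known only that the representable integers have positive density (see \cite{ES}). Very recently, building on \cite{KZ}, Ding, Li, Liu, Sun and Zhao \cite{DLLSZ} proved that $\mathcal E_8$ is finite. Their argument rests on a mean square estimate for four cubes of primes, in which the major arcs are treated with a saving of a power of the logarithm. In this paper we lower all three exponents in \eqref{zhao}.

\begin{theorem}\label{main}
Let $\delta=1/2000$. Then $E_4(N)\ll N^{1-\delta}$, and
\begin{equation}\label{new}
E_5(N)\ll N^{5/6-\delta},\qquad E_6(N)\ll N^{2/3-2\delta},\qquad E_7(N)\ll N^{1/3-2\delta}.
\end{equation}
\end{theorem}

Two new estimates lead to this result. The first, Proposition \ref{mean}, is a mean value for four cubes in diminishing ranges, with arbitrary bounded weights. As in \cite{KZ,DLLSZ}, we use Vaughan's sixth moment \cite{V85}, and we remove the weights from the largest pair of variables by Zhao's application of Cauchy's inequality \cite{Zhao}. The new step is to dissect the circle at three nested scales and to apply H\"older's inequality only at the coarsest one. This lets us use differencing on three of the variables at once, and it avoids the Kuznetsov formula, which is needed in the first proof in \cite{DLLSZ}.

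The second, Proposition \ref{growth}, concerns the effect of one more cube on an exceptional set. The relation of Kawada and Wooley \cite{KW} has, in effect, the form
\[
E_{s+1}(N)\ll N^{\epsilon-1/6}E_s(3N)+N^{\epsilon-2}E_s(3N)^3.
\]
Its last term dominates when $E_s$ is large, and from our bound for four cubes it would give only $E_5(N)\ll N^{1-3\delta+\epsilon}$. We remove that term whenever $E_s$ has any power saving. The point is that two distinct primes are coprime, and that Weyl's bound survives when a sum over pairs of integers is restricted to coprime pairs. The later steps, from five cubes to six and from six to seven, use an inequality of Davenport \cite{Dav39}, in the manner of \cite{KW}.

One further step recovers the finiteness of $\mathcal E_8$. The method does not reach the finiteness of $\mathcal E_s$ for any $s\le7$, and that conjecture remains open. We have not tried to optimize $\delta$. The implied constants in Theorem \ref{main} are ineffective, because we use Siegel's theorem.

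\begin{notation}
A statement containing $\epsilon$ is asserted for every fixed $\epsilon>0$, with implied constants depending on $\epsilon$. We use $c$ for positive absolute constants, which may change from line to line, and $p$ for primes. The functions $\mu$, $\phi$ and $\tau$ have their usual meanings. We put $e(x)=\exp(2\pi ix)$ and $e_q(x)=e(x/q)$, and $\|x\|$ is the distance from $x$ to $\mathbb Z$. The relation $x\sim X$ means $X<x\le2X$. A star restricts a sum to reduced residues. We write
\[
\Delta_h(x)=(x+h)^3-x^3.
\]
A \emph{cubic sum of length $X$} is any function $\sum_{x\sim X}a(x)e(\alpha x^3)$ with $|a(x)|\le1$. Estimates for such sums are always uniform in the coefficients.
\end{notation}

\section{Outline of the proof}\label{outline}

We begin with four cubes. Let $P$ be large, and put $L=\log P$ and
\begin{equation}\label{sizes}
P_1=P,\qquad P_2=P^{8/9},\qquad P_3=P_2^{5/6}=P^{20/27},\qquad P_4=P_3^{5/6}=P^{50/81}.
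\end{equation}
Define
\[
g_i(\alpha)=\sum_{p\sim P_i}(\log p)e(\alpha p^3),\qquad \mathcal G(\alpha)=g_1(\alpha)g_2(\alpha)g_3(\alpha)g_4(\alpha),\qquad Y=P^{-2}P_2P_3P_4 .
\]
If $n\in\mathcal E_4$, then
\begin{equation}\label{vanish}
\int_0^1\mathcal G(\alpha)e(-n\alpha)\,d\alpha=0.
\end{equation}
We set
\[
Q=P^{1/200},\qquad B=QP_2^{-3}.
\]
Let $\mathfrak M$ be the union of the disjoint arcs $\|\alpha-a/q\|\le B$ with $1\le a\le q\le Q$ and $(a,q)=1$, and let $\mathfrak m$ be its complement in $[0,1)$. In \S\ref{major} we prove that
\begin{equation}\label{majorbound}
\bigg|\int_{\mathfrak M}\mathcal G(\alpha)e(-n\alpha)\,d\alpha\bigg|\gg YL^{-c}\qquad(n\in\mathcal A_4,\ n\sim2P^3).
\end{equation}
The minor arcs are handled by the following estimate, proved in \S\ref{meansec}.

\begin{proposition}\label{mean}
For $1\le i\le4$, let $f_i$ be a cubic sum of length $P_i$. Let $\mathfrak B\subseteq[0,1)$ be measurable, and suppose that $|f_2(\alpha)|^2\le\xi P_2^2$ on $\mathfrak B$. Then
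\[
\int_{\mathfrak B}|f_1f_2f_3f_4|^2\,d\alpha\ll Y^2P^{3+\epsilon}\big(P^{-1/648}+\xi^{1/3}\big).
\]
\end{proposition}

In \S\ref{minor} we combine these results to obtain
\begin{equation}\label{four}
E_4(N)\ll N^{1-\delta_0+\epsilon},\qquad\delta_0=1/1944.
\end{equation}

To pass to more variables, observe that if $n$ is not a sum of $s+1$ cubes of primes, then no number $n-p^3$ is a sum of $s$ cubes of primes. So a large exceptional set for $s+1$ cubes forces a larger one for $s$ cubes. The next result measures the increase.

\begin{proposition}\label{growth}
Let $X$ be large, let $\mathcal P$ be a set of $\gg X/\log X$ primes $p\sim X$, and let $\mathcal Z$ be a set of $Z$ integers. Let $E$ be the number of distinct integers $n-p^3$ with $n\in\mathcal Z$ and $p\in\mathcal P$. Then
\begin{equation}\label{growth1}
E\gg X^{-\epsilon}\min\big(X^{1/2}Z,\,X^3\big)
\end{equation}
and
\begin{equation}\label{growth2}
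Z\ll X^{\epsilon}\big(EX^{-1}+E^2X^{-3}\big).
\end{equation}
\end{proposition}

Here \eqref{growth2} is Davenport's inequality, while \eqref{growth1} depends on Lemma \ref{coprime} below. We prove both in \S\ref{more}, and there deduce \eqref{new} from \eqref{four}.

\section{Exponential sum estimates}

We first record some facts about complete sums. For a character $\chi$ modulo $q$, write
\begin{gather*}
S(q,a,b)=\sum_{x=1}^qe_q(ax^3+bx),\qquad C(\chi,a)=\sum_{x=1}^q\chi(x)e_q(ax^3),\\
R(q,a)=\sum_{\substack{1\le x,y\le q\\(x,y,q)=1}}e_q\big(a(x^3-y^3)\big).
\end{gather*}
We abbreviate $S(q,a,0)$ to $S(q,a)$, and write $C(q,a)$ for $C(\chi,a)$ when $\chi$ is principal.

\begin{lemma}\label{complete}
Suppose that $(a,q)=1$.
\begin{enumerate}
\item[(i)] $S(q,a)\ll q^{2/3}$ and $|S(q,a,b)|^2\ll q^{7/6+\epsilon}(q,b)$.
\item[(ii)] $|C(\chi,a)|\le\tau(q)^2q^{1/2}$.
\item[(iii)] If $q=p^l$ with $l\ge2$ and $q\ne9$, then $C(q,a)=0$.
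\item[(iv)] $R(q,a)\ll q^{1+\epsilon}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first bound in (i) is \cite[Theorem 4.2]{Vbook}. The second is the product of the bounds $S(q,a,b)\ll q^{2/3+\epsilon}$ and $S(q,a,b)\ll q^{1/2+\epsilon}(q,b)$, which are \cite[Theorem 7.1 and Lemma 4.1]{Vbook}.

By orthogonality of characters,
\begin{equation}\label{gauss}
C(\chi,a)=\sum_{\psi^3=\chi}\ \sum_{y=1}^q\psi(y)e_q(ay).
\end{equation}
There are at most $\tau(q)^2$ characters $\psi$ here, and each Gauss sum has modulus at most $q^{1/2}$. This gives (ii).

For (iii), replace $x$ by $x+p^{l-1}z$ if $p\ne3$, or by $x+3^{l-2}z$ if $p=3$, and average over $z$ modulo $p$.

The Chinese remainder theorem reduces (iv) to the bound $R(p^l,a)\ll p^l$. With $S=S(p^l,a)$ and $C=C(p^l,a)$, we have $R(p^l,a)=C\overline S+(S-C)\overline C$. By (iii), this vanishes unless $l=1$ or $p^l=9$. When $l=1$ we have $S=C+1$, and (ii) applies.
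\end{proof}

For $U\ge1$ and $M\ge2$, put
\[
\Psi(\alpha;U,M)=\sum_{q\le U}\sum_{a=1}^q\frac1{q(1+M\|\alpha-a/q\|)}.
\]
The next lemma is a form of the device used by Br\"udern \cite{Bru} and Bourgain \cite{Bou}. Here and later we use the Fej\'er kernel
\begin{equation}\label{fejer}
k_V(\beta)=\bigg|\frac1V\sum_{v=1}^Ve(v\beta)\bigg|^2=\frac1V\sum_{|n|<V}\Big(1-\frac{|n|}V\Big)e(n\beta),
\end{equation}
which is at least $4/\pi^2$ when $\|\beta\|\le1/(2V)$.

\begin{lemma}\label{prune}
There are numbers $\psi(n)\ge0$, with $\psi(0)\ll UM^{\epsilon-1}$ and $\psi(n)\ll M^{\epsilon-1}$ for $n\ne0$, such that
\[
\Psi(\alpha;U,M)\le\sum_{|n|\le M}\psi(n)e(n\alpha).
\]
\end{lemma}

\begin{proof}
Let $\kappa(\beta)=M^{-1}\sum_VVk_V(\beta)$, where $V$ runs over the powers of $2$ in $[1,M]$. Keeping only the largest $V$ with $2V\|\beta\|\le1$, we see that $\kappa(\beta)\gg(1+M\|\beta\|)^{-1}$. The Fourier coefficients of $\kappa$ are nonnegative, are $O(M^{-1}\log M)$, and vanish for $|n|>M$. Now $\Psi\ll\sum_{q\le U}q^{-1}\sum_{a=1}^q\kappa(\alpha-a/q)$. The $n$th coefficient of this majorant is that of $\kappa$, multiplied by the number of $q\le U$ dividing $n$.
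\end{proof}

We come to the sum over coprime pairs. Without the coprimality condition, the bound below would be false: at $\alpha=1/p^3$, with $p$ a small power of $X$, the unrestricted sum has order $X^2p^{-2}$.

\begin{lemma}\label{coprime}
For $X\ge2$ and all real $\alpha$, we have
\[
F(\alpha)=\sum_{\substack{x,y\sim X\\(x,y)=1}}e\big(\alpha(x^3-y^3)\big)\ll X^{3/2+\epsilon}+X^{2+\epsilon}\,\Psi(\alpha;X^{1/2},X^3).
\]
\end{lemma}

\begin{proof}
We use \cite[Theorem 4.1]{Vbook}: if $(b,r)=1$ and $W=r(1+U^3|\theta|)$, then
\begin{equation}\label{weyl}
\sum_{u\sim U}e\big((b/r+\theta)u^3\big)=r^{-1}S(r,b)\int_U^{2U}e(\theta t^3)\,dt+O\big(W^{1/2+\epsilon}\big).
\end{equation}
The integral is $O(U(1+U^3|\theta|)^{-1})$, so the main term is $O(UW^{-1/3})$.

Choose coprime $a,q$ with $1\le q\le X^{3/2}$ and $|q\alpha-a|\le X^{-3/2}$, and put $\beta=\alpha-a/q$. By M\"obius inversion,
\[
F(\alpha)=\sum_{d\le2X}\mu(d)|F_d|^2,\qquad F_d=\sum_{u\sim X/d}e(\alpha d^3u^3).
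\]
Define
\[
v(\beta)=\int_X^{2X}e(\beta t^3)\,dt,\qquad V_d=\frac{S(q,ad^3)}{qd}\,v(\beta),\qquad W_d=\frac{q(1+X^3|\beta|)}{(q,d^3)}.
\]
Applying \eqref{weyl} with $b/r=ad^3/q$ gives $F_d=V_d+O(W_d^{1/2+\epsilon})$ and $V_d\ll(X/d)W_d^{-1/3}$. We claim that
\begin{equation}\label{claim}
|F_d|^2-|V_d|^2\ll X^{3/2+\epsilon}/d\qquad(d\le X^{1/2}).
\end{equation}

\emph{Case 1:} $W_d\le X^{3/2}/d$. The left side of \eqref{claim} is $\ll X^\epsilon((X/d)W_d^{1/6}+W_d)$, which is acceptable.

\emph{Case 2:} $W_d>X^{3/2}/d$. Now $|V_d|^2\ll X/d$, so it suffices to bound $F_d$. Put $U=X/d$. Choose coprime $b,r$ with $1\le r\le U^{3/2}$ and $|rd^3\alpha-b|\le U^{-3/2}$, and let $W=r+U^3|rd^3\alpha-b|$. By \eqref{weyl},
\[
|F_d|^2\ll U^2W^{-2/3}+U^{3/2+\epsilon}.
\]
This is acceptable if $W\ge\frac14X^{3/4}d^{-3/2}$. Suppose that this inequality fails. Since $d\le X^{1/2}$, we then have
\[
rd^3<\tfrac14X^{3/2},\qquad|rd^3\alpha-b|<\tfrac14X^{-3/2},
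\]
and therefore
\[
|ard^3-bq|\le rd^3|q\alpha-a|+q|rd^3\alpha-b|<1.
\]
Hence $b/r=ad^3/q$, and so $W=W_d$. This is impossible, because $W<X^{3/4}$ and $W_d>X$. We have proved \eqref{claim}.

For $d>X^{1/2}$ we use the trivial bounds $F_d,V_d\ll X/d$. It follows that
\begin{equation}\label{Fmain}
F(\alpha)=|v(\beta)|^2\sum_{d=1}^\infty\frac{\mu(d)}{d^2}\bigg|\frac{S(q,ad^3)}q\bigg|^2+O\big(X^{3/2+\epsilon}\big).
\end{equation}
Write a squarefree $d$ as $d_1d_2$, with $d_1\mid q$ and $(d_2,q)=1$. Then $S(q,ad^3)$ is $d_1$ times the sum of $e_q(ax^3)$ over the residues $x$ modulo $q$ that are divisible by $d_1$. Hence the series in \eqref{Fmain} equals
\[
q^{-2}R(q,a)\prod_{p\nmid q}(1-p^{-2}).
\]
By Lemma \ref{complete}(iv), the main term in \eqref{Fmain} is $O(X^{2+\epsilon}q^{-1}(1+X^3|\beta|)^{-2})$. If $q>X^{1/2}$ this is $O(X^{3/2+\epsilon})$, and otherwise it is $O(X^{2+\epsilon}\Psi(\alpha;X^{1/2},X^3))$.
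\end{proof}

Fix a smooth function $w\ge0$, supported in $[1/2,3]$, with $w\ge1$ on $[1,2]$. In the next lemma it matters that the exponent of $\Psi$ exceeds $1/2$.

\begin{lemma}\label{kernel}
Let $X^{2/3}\le H\le2X^{2/3}$ and $M=HX^2$. Then
\[
G(\alpha)=\sum_{1\le h\le H}\sum_xw(x/X)e\big(\alpha\Delta_h(x)\big)\ll HX\big(X^{-1/2+\epsilon}+\Psi(\alpha;X,M)^{2/3}\big).
\]
\end{lemma}

\begin{proof}
Fix a small $\eta>0$. Choose coprime $a,q$ with $1\le q\le MX^{\eta-1}$ and $|q\alpha-a|\le X^{1-\eta}/M$, and put $\beta=\alpha-a/q$.

\emph{Case 1:} $q>X^{1-\eta}$. We have $\Delta_h(x+l)-\Delta_h(x)=6hlx+3hl(h+l)$. Cauchy's inequality, Weyl differencing and \cite[Lemma 2.2]{Vbook} give
\[
|G(\alpha)|^2\ll HX^\epsilon\Big(HX+\sum_{1\le m\le18HX}\min\big(X,\|m\alpha\|^{-1}\big)\Big)\ll H^2X^{2+\epsilon}\Big(\frac1q+\frac1X+\frac qM\Big).
\]
Thus $G(\alpha)\ll HX^{1/2+\eta}$.

\emph{Case 2:} $q\le X^{1-\eta}$. The $j$th derivative of $t\mapsto w(t/X)e(\beta\Delta_h(t))$ is
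\[
\ll_j(X^{-1}+|\beta|HX)^j\ll_j(qX^\eta)^{-j}.
\]
We apply Poisson summation in $x$ on each residue class modulo $q$. After repeated integration by parts, the nonzero frequencies contribute $O(1)$ for each $h$. Therefore
\[
G(\alpha)=\frac1q\sum_{1\le h\le H}J(h)\sum_{x=1}^qe_q\big(a\Delta_h(x)\big)+O(H),\qquad J(h)=\int w(t/X)e\big(\beta\Delta_h(t)\big)\,dt.
\]
By orthogonality,
\[
\sum_{x=1}^qe_q\big(a\Delta_h(x)\big)=\frac1q\sum_{-q/2<b\le q/2}|S(q,a,b)|^2e_q(-bh).
\]
For real $h\in[1,H]$, two integrations by parts show that
\[
J(h)\ll X(1+|\beta|hX^2)^{-2},\qquad J'(h)\ll|\beta|X^3(1+|\beta|hX^2)^{-2}.
\]
So $\sum_h|J(h)|\ll HX(1+M|\beta|)^{-1}$, and $J$ has total variation $O(X)$. For $b\ne0$, partial summation gives $\sum_hJ(h)e_q(-bh)\ll Xq/|b|$. By Lemma \ref{complete}(i),
\[
G(\alpha)\ll\frac{HXq^{-2/3}}{1+M|\beta|}+Xq^{1/6+\epsilon}\sum_{1\le b\le q}\frac{(q,b)}b+H\ll HX\Psi(\alpha;X,M)^{2/3}+X^{7/6+\epsilon}.
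\]
Since $X^{7/6}\le HX^{1/2}$ and $\eta$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{primesum}
For $\alpha\in\mathfrak m$, we have $g_2(\alpha)\ll P_2^{1+\epsilon}Q^{-1/2}$.
\end{lemma}

\begin{proof}
Put $X=P_2$. Choose coprime $a,q$ with $1\le q\le X^{5/2}$ and $|q\alpha-a|<X^{-5/2}$. Harman \cite[Theorem 1]{Harman} proved that
\[
g_2(\alpha)\ll X^{1+\epsilon}\big(q^{-1}+X^{-1/2}+qX^{-3}\big)^{1/16},
\]
and this suffices when $q>X^{1/2}$. Otherwise, $W=q+X^3|q\alpha-a|$ is at most $2X^{1/2}$, and $W>Q$ because $\alpha\in\mathfrak m$. We then use Ren's estimate \cite[Theorem 1.1]{Ren2},
\[
g_2(\alpha)\ll X^{1+\epsilon}\big(W^{-1/2}+X^{-1/5}+(W/X)^{1/2}\big).\qedhere
\]
\end{proof}

\section{The mean value estimate}\label{meansec}

In this section we prove Proposition \ref{mean}. When $M$ is a power of $2$, let $\mathcal J(M)$ be the partition of $[0,1)$ into the intervals $[j/M,(j+1)/M)$. We first describe how the mean square of a cubic sum is distributed among these intervals.

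\begin{lemma}\label{local}
Let $f$ be a cubic sum of length $X$. Let $M$ be a power of $2$ with $X^2\le M\le X^3$, and put $H=MX^{-2}$. There are numbers $B(J)\ge0$, for $J\in\mathcal J(M)$, such that
\begin{equation}\label{local1}
X\int_J|f(\alpha)|^2\,d\alpha\ll H^{-1}+B(J),\qquad\sum_JB(J)^4\ll X^\epsilon.
\end{equation}
If $X^{2/3}\le H\le2X^{2/3}$, then for each fixed $\eta>0$ we also have
\begin{equation}\label{local2}
\sum_{B(J)>X^{-1/4+\eta}}B(J)^3\ll X^\epsilon.
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha_J$ be the left endpoint of $J$. We majorize the indicator function of $J$ by a constant multiple of $k_{M/2}(\alpha-\alpha_J)$. By \eqref{fejer},
\[
\int_J|f(\alpha)|^2\,d\alpha\ll M^{-1}\big(X+|T(\alpha_J)|\big),\qquad T(\alpha)=\sum_{1\le h\le H}\sum_{x\sim X}t(h,x)e\big(\alpha\Delta_h(x)\big).
\]
Here the coefficients $t(h,x)$ do not depend on $J$, have modulus at most $1$, and vanish unless $\Delta_h(x)<M/2$. The first part of \eqref{local1} therefore holds with $B(J)=|T(\alpha_J)|/(HX)$.

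The frequencies of $T^2$ lie in $[0,M)$, so orthogonality gives
\[
\sum_J|T(\alpha_J)|^4=M\int_0^1|T|^4\,d\alpha\le M\int_0^1|T_0|^4\,d\alpha,
\]
where $T_0$ is the sum $T$ with all coefficients equal to $1$. We bound the last integral as in Hua's lemma. By Cauchy's inequality, $|T_0(\alpha)|^2\le H\sum_mr(m)e(m\alpha)$, where $r(m)$ counts the triples $(h,x,y)$ with
\begin{equation}\label{second}
\Delta_h(x)-\Delta_h(y)=3h(x-y)(x+y+h)=m.
\end{equation}
Thus $r(0)\ll HX$, and $r(m)\ll X^\epsilon$ for $m\ne0$. The Fourier coefficients of $|T_0|^2$ are nonnegative and have sum $O(H^2X^2)$. The constant one is $O(HX^{1+\epsilon})$, since $h\mid\Delta_h(x)$. Hence $\int_0^1|T_0|^4\,d\alpha\ll H^3X^{2+\epsilon}$, and this completes the proof of \eqref{local1}.

For \eqref{local2}, let $\lambda\ge X^{-1/4+\eta}$, and let $\alpha_1,\dots,\alpha_R$ be the points $\alpha_J$ with $B(J)>\lambda$. Choose $z_r$ of modulus $1$ with $z_rT(\alpha_r)=|T(\alpha_r)|$. By Cauchy's inequality,
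\[
(R\lambda HX)^2\ll HX\sum_{1\le h\le H}\sum_xw(x/X)\Big|\sum_rz_re\big(\alpha_r\Delta_h(x)\big)\Big|^2\le HX\sum_{r,s}|G(\alpha_r-\alpha_s)|.
\]
We insert Lemma \ref{kernel}. The term $X^{-1/2+\epsilon}$ is negligible in comparison with $\lambda^2$, so that
\[
R^2\lambda^2\ll\sum_{r,s}\Psi(\alpha_r-\alpha_s;X,M)^{2/3}.
\]
The $\alpha_r$ are distinct multiples of $1/M$. H\"older's inequality, Lemma \ref{prune} and orthogonality now give
\[
R^2\lambda^3\ll\sum_{r,s}\Psi(\alpha_r-\alpha_s;X,M)\le\sum_{|n|\le M}\psi(n)\Big|\sum_re(n\alpha_r)\Big|^2\ll X^\epsilon\big(R^2X/M+R\big).
\]
Since $X/M\le X^{-5/3}$ and $\lambda^3\ge X^{-3/4}$, we conclude that $R\ll X^\epsilon\lambda^{-3}$. As $B(J)\ll1$, a dyadic sum over $\lambda$ yields \eqref{local2}.
\end{proof}

We shall need to replace cubic sums by their local maxima. For a cubic sum $f$ of length $X$, put
\[
f^*(\alpha)=\sup_{|t|\le X^{-3}}|f(\alpha+t)|.
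\]
Let $f^{[j]}$ be the cubic sum obtained from $f$ by multiplying the coefficient at $x$ by $(x/2X)^{3j}$. Expanding $e(tx^3)$ in a power series and applying H\"older's inequality, we find that
\begin{equation}\label{taylor}
f^*(\alpha)^m\ll_m\sum_{j=0}^\infty\frac{(16\pi)^j}{j!}\,|f^{[j]}(\alpha)|^m\qquad(m\ge1).
\end{equation}
In particular, by Minkowski's inequality, \eqref{local1} holds with $f^*$ in place of $f$, for suitable $B(J)$.

We also use Hua's lemma and Vaughan's estimate \cite{V85}. These state that
\[
\int_0^1|f|^4\,d\alpha\ll X^{2+\epsilon},\qquad\int_0^1|f|^8\,d\alpha\ll X^{5+\epsilon},\qquad\int_0^1|f|^2|g|^4\,d\alpha\ll X^{8/3+\epsilon},
\]
when $f$ and $g$ are the cubic sums of lengths $X$ and $X^{5/6}$ with all coefficients equal to $1$. By orthogonality they hold for arbitrary cubic sums of these lengths. By \eqref{taylor} they then hold for $f^*$ and $g^*$.

\begin{proof}[Proof of Proposition \ref{mean}]
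For $i=2,3,4$, let $M_i$ be the power of $2$ with $P_i^3\le M_i<2P_i^3$, and write $\mathcal J_i=\mathcal J(M_i)$. Then $\mathcal J_2$ refines $\mathcal J_3$, and $\mathcal J_3$ refines $\mathcal J_4$. Put $H_i=M_{i+1}P_i^{-2}$ for $i=1,2,3$. By \eqref{sizes},
\begin{equation}\label{Hsizes}
P^{2/3}\le H_1<2P^{2/3},\qquad H_1\asymp P_4^{27/25},\qquad H_2\asymp P_4^{18/25},\qquad H_3\asymp P_4^{3/5}.
\end{equation}
Define
\begin{align*}
u_i(I)&=P_i^{-2}\sup_{\alpha\in I}|f_i(\alpha)|^2&&(I\in\mathcal J_i,\ i=2,3,4),\\
A_1(I)&=P\int_I|f_1(\alpha)|^2\,d\alpha&&(I\in\mathcal J_2),\\
A_i(J)&=\sum_{I\in\mathcal J_i,\ I\subseteq J}u_i(I)&&(J\in\mathcal J_{i+1},\ i=2,3).
\end{align*}
We have $u_i(I)\le P_i^{-2}f_i^*(\alpha)^2$ for every $\alpha\in I$, so $A_i(J)\ll P_i\int_J(f_i^*)^2\,d\alpha$ for $i=2,3$. Lemma \ref{local} therefore supplies functions $B_i$ on $\mathcal J_{i+1}$ with
\begin{equation}\label{AB}
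A_i(J)\ll H_i^{-1}+B_i(J),\qquad\sum_{J\in\mathcal J_{i+1}}B_i(J)^4\ll P^\epsilon\qquad(i=1,2,3),
\end{equation}
and $B_1$ also satisfies \eqref{local2} with $X=P$.

From now on, $\|\cdot\|_m$ is the $\ell^m$ norm on $\mathcal J_4$, taken with counting measure. Since $u_4(J)^m\ll P_4^{3-2m}\int_J(f_4^*)^{2m}\,d\alpha$, Parseval's identity and Hua's lemma give
\[
\|u_4\|_1\ll P_4^2,\qquad\|u_4\|_2\ll P_4^{1/2+\epsilon},\qquad\|u_4\|_4\ll P^\epsilon.
\]
By interpolation,
\begin{equation}\label{unorms}
\|u_4\|_{4/3}\ll P_4^{5/4+\epsilon},\qquad\|u_4\|_{3/2}\ll P_4^{1+\epsilon},\qquad\|u_4\|_{12/5}\ll P_4^{1/3+\epsilon}.
\end{equation}
Vaughan's estimate gives
\begin{equation}\label{sixth}
\|A_3u_4^2\|_1\ll P_3P_4^{-4}\int_0^1(f_3^*)^2(f_4^*)^4\,d\alpha\ll P_3^{1/3+\epsilon}\ll P^{20/81+\epsilon}.
\end{equation}

Put $u(I)=\min(u_2(I),\xi)$. The integral in the proposition is at most $Y^2P^3\Sigma$, where
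\[
\Sigma=\sum_{J\in\mathcal J_4}u_4(J)\sum_{\substack{I'\in\mathcal J_3\\I'\subseteq J}}u_3(I')\sum_{\substack{I\in\mathcal J_2\\I\subseteq I'}}A_1(I)u(I).
\]
Fix a small $\eta>0$. Call $I\in\mathcal J_2$ \emph{large} if $B_1(I)>P^{-1/4+\eta}$, and \emph{small} otherwise. We transfer all our information to the coarsest partition by setting, for $J\in\mathcal J_4$,
\begin{gather*}
b_1(J)=H_1^{-1}+\max_{\substack{I\subseteq J\\I\text{ small}}}B_1(I),\qquad d(J)=\bigg(\sum_{\substack{I\subseteq J\\I\text{ large}}}B_1(I)^3\bigg)^{1/3},\\
b_2(J)=\max_{I'\in\mathcal J_3,\ I'\subseteq J}B_2(I'),\qquad b_3(J)=B_3(J),
\end{gather*}
where an empty maximum is $0$. Note that $M_4H_1^{-4}\ll1$. By \eqref{AB} and \eqref{local2},
\begin{equation}\label{bnorms}
\|b_i\|_4\ll P^\epsilon\quad(i=1,2,3),\qquad\|b_1\|_\infty\ll P^{-1/4+\eta},\qquad\|d\|_3\ll P^\epsilon.
\end{equation}
In the innermost sum of $\Sigma$ we treat the large intervals by H\"older's inequality, using $u^{3/2}\le\xi^{1/2}u_2$. This gives
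\[
\sum_{I\subseteq I'}A_1(I)u(I)\ll b_1(J)A_2(I')+d(J)\xi^{1/3}A_2(I')^{2/3}.
\]
Since $A_2(I')\ll H_2^{-1}+b_2(J)$, it follows that $\Sigma\ll\Sigma_1+\xi^{1/3}\Sigma_2$, where
\[
\Sigma_1=\big\|b_1\big(H_2^{-1}+b_2\big)A_3u_4\big\|_1,\qquad\Sigma_2=\big\|d\big(H_2^{-2/3}+b_2^{2/3}\big)A_3u_4\big\|_1.
\]

To bound $\Sigma_2$, we use $A_3\ll H_3^{-1}+b_3$. Apply H\"older's inequality with $d\in\ell^3$, $b_2^{2/3}\in\ell^6$ and $b_3\in\ell^4$. By \eqref{Hsizes}, \eqref{unorms} and \eqref{bnorms},
\begin{align*}
\Sigma_2&\ll P^\epsilon\Big(\|u_4\|_4+H_2^{-2/3}\|u_4\|_{12/5}+H_3^{-1}\|u_4\|_2+H_2^{-2/3}H_3^{-1}\|u_4\|_{3/2}\Big)\\
&\ll P^\epsilon\big(1+P_4^{-11/75}+P_4^{-1/10}+P_4^{-2/25}\big)\ll P^\epsilon.
\end{align*}

In $\Sigma_1$ we use the same bound for $A_3$ in the term containing $H_2^{-1}$. In the term containing $b_2$ we use its consequence $A_3\ll H_3^{-1}+(A_3b_3)^{1/2}$. H\"older's inequality yields
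\[
\Sigma_1\ll\|b_1\|_8\|b_2\|_4\|b_3\|_4^{1/2}\|A_3u_4^2\|_1^{1/2}+P^\epsilon\Big(\big(H_2^{-1}+H_3^{-1}\big)\|u_4\|_2+(H_2H_3)^{-1}\|u_4\|_{4/3}\Big).
\]
By \eqref{bnorms}, $\|b_1\|_8\ll P^{-1/8+\eta}$. Hence \eqref{sixth} gives
\[
\Sigma_1\ll P^{-1/8+10/81+2\eta}+P_4^{-7/100+\epsilon}\ll P^{-1/648+2\eta}.
\]
Since $\eta$ is arbitrary, this proves the proposition.
\end{proof}

\section{The proof of Theorem \ref{main}}

\subsection{The major arcs}\label{major}

We prove \eqref{majorbound} by expanding in Dirichlet characters. As in the work of Liu and Zhan \cite{LZ}, the decay of the singular series with the conductors allows $Q$ to be a power of $P$. Throughout, $n\in\mathcal A_4$ and $n\sim2P^3$.

Every prime occurring in $g_i$ exceeds $Q$. So for $q\le Q$ and $(a,q)=1$,
\[
g_i(a/q+\beta)=\frac1{\phi(q)}\sum_{\chi\bmod q}C(\overline\chi,a)\sum_{p\sim P_i}\chi(p)(\log p)e(\beta p^3),
\]
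and in the inner sum we may replace $\chi$ by the primitive character inducing it. Thus
\begin{equation}\label{expand}
\int_{\mathfrak M}\mathcal G(\alpha)e(-n\alpha)\,d\alpha=\sum_{\boldsymbol\chi}\mathfrak S(\boldsymbol\chi)\mathfrak J(\boldsymbol\chi).
\end{equation}
Here $\boldsymbol\chi=(\chi_1,\dots,\chi_4)$ runs over the quadruples of primitive characters whose conductors have least common multiple $r=r(\boldsymbol\chi)\le Q$. Writing $\chi_{i,q}$ for the character modulo $q$ induced by $\chi_i$, we have
\begin{gather*}
\mathfrak S(\boldsymbol\chi)=\sum_{q\le Q,\ r\mid q}\phi(q)^{-4}\sideset{}{^*}\sum_{a\bmod q}e_q(-an)\prod_{i=1}^4C(\overline{\chi_{i,q}},a),\\
\mathfrak J(\boldsymbol\chi)=\sum_{p_1\sim P_1}\cdots\sum_{p_4\sim P_4}D(p_1^3+\dots+p_4^3-n)\prod_{i=1}^4\chi_i(p_i)\log p_i,
\end{gather*}
where $D(u)=\int_{-B}^Be(\beta u)\,d\beta$. By Lemma \ref{complete}(ii),
\begin{equation}\label{Schi}
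|\mathfrak S(\boldsymbol\chi)|\le\sum_{q\le Q,\ r\mid q}\tau(q)^8q^2\phi(q)^{-3}\ll r^{-1/2}L^c.
\end{equation}

Put $U_1=P^{1/3}Q^{10}$ and $U_2=U_3=U_4=Q^{10}$, so that $U_i\le P_i^{1/2}$. For a primitive character $\chi$ of conductor at most $Q$, let $\iota(\chi)$ be $1$ if the conductor is $1$, and $0$ otherwise. Define
\[
\varrho_i(t,\chi)=\iota(\chi)-\sum_\rho t^{\rho-1},\qquad\Omega_i(\chi)=\sum_\rho P_i^{\Re\rho-1},
\]
where $\rho$ runs over the nontrivial zeros of $L(s,\chi)$ with $|\Im\rho|\le U_i$. The explicit formula \cite[\S\S17, 19]{Dav} and partial summation show that, for any continuously differentiable function $h$ on $[P_i,2P_i]$,
\begin{equation}\label{explicit}
\sum_{p\sim P_i}\chi(p)(\log p)h(p)=\int_{P_i}^{2P_i}h(t)\varrho_i(t,\chi)\,dt+O\bigg(\frac{P_iL^2}{U_i}\Big(\sup|h|+\int_{P_i}^{2P_i}|h'(t)|\,dt\Big)\bigg).
\end{equation}

By \cite[Theorem 12.2]{Mont}, these $L$-functions have in all $O((Q^2U_i)^{5(1-\sigma)/2}L^{14})$ zeros with $\Re\rho\ge\sigma$ and $|\Im\rho|\le U_i$. Our parameters satisfy $(Q^2U_i)^{5/2}\le P_i^{59/60}$. So for $z\ge0$, the zeros with $\Re\rho\le1-z$ contribute $O(P_i^{-z/60}L^{15})$ to $\sum_\chi\Omega_i(\chi)$. Taking $z=0$, we get
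\begin{equation}\label{Omega1}
\sum_\chi\Omega_i(\chi)\ll L^{15}.
\end{equation}
Suppose next that the conductor of $\chi$ is at most a fixed power of $L$. The zero-free region \cite[Satz VIII.6.2]{Prachar} and Siegel's theorem then give $1-\Re\rho\gg L^{-4/5}$ for all the zeros in question. For such $\chi$,
\begin{equation}\label{Omega2}
\Omega_i(\chi)\ll\exp(-L^{1/6}).
\end{equation}

We have $D(u)\ll B(1+B|u|)^{-1}$ and $D'(u)\ll B^2(1+B|u|)^{-1}$. Hence, uniformly for $m\ll P^3$,
\begin{equation}\label{Dint}
\int_P^{2P}|D(t^3-m)|\,dt\ll P^{-2}L,\qquad\int_P^{2P}|D'(t^3-m)|\,dt\ll BP^{-2}L.
\end{equation}
Apply \eqref{explicit} to the sum over $p_1$ in $\mathfrak J(\boldsymbol\chi)$. By \eqref{Dint}, the function $D(t^3-m)$ has total variation $O(BL)$ on $[P,2P]$. So the total error is
\[
\ll PU_1^{-1}BL^3P_2P_3P_4=YL^3Q^{-9}.
\]
The resulting integral over $t_1$ is a function of $(t_2,t_3,t_4)$ which, by \eqref{Omega1} and \eqref{Dint}, is $O(P^{-2}L^c)$. Its derivative in $t_i$ is $O(BP_i^2P^{-2}L^c)$, and $BP_i^3\le Q$ for $i\ge2$. We may therefore apply \eqref{explicit} to $p_2,p_3,p_4$ in turn, each time with an error $O(YL^cQ^{-9})$.

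Finally, we use $|\varrho_i(t,\chi)-\iota(\chi)|\le\Omega_i(\chi)$ and \eqref{Dint} once more. The outcome is
\begin{equation}\label{Jchi}
\mathfrak J(\boldsymbol\chi)=\mathfrak J_0\prod_{i=1}^4\iota(\chi_i)+O\big(YL\,\Omega(\boldsymbol\chi)+YL^cQ^{-9}\big),
\end{equation}
where
\begin{gather*}
\mathfrak J_0=\int_{P_1}^{2P_1}\!\!\cdots\int_{P_4}^{2P_4}D(t_1^3+\dots+t_4^3-n)\,dt_4\cdots dt_1,\\
\Omega(\boldsymbol\chi)=\prod_{i=1}^4\big(\iota(\chi_i)+\Omega_i(\chi_i)\big)-\prod_{i=1}^4\iota(\chi_i).
\end{gather*}
We insert \eqref{Jchi} in \eqref{expand}. There are at most $Q^8$ quadruples, so the last error term contributes $O(YL^cQ^{-1})$. Let $A'$ be a large constant. By \eqref{Schi} and \eqref{Omega1}, the quadruples with $r>L^{A'}$ contribute $O(L^{c-A'/2})$ to $\sum|\mathfrak S(\boldsymbol\chi)|\Omega(\boldsymbol\chi)$, where $c$ does not depend on $A'$. The other quadruples are covered by \eqref{Omega2}. Consequently, for every fixed $A>0$,
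\begin{equation}\label{asymp}
\int_{\mathfrak M}\mathcal G(\alpha)e(-n\alpha)\,d\alpha=\mathfrak J_0\sum_{q\le Q}\mathfrak a(q)+O(YL^{-A}),
\end{equation}
where
\[
\mathfrak a(q)=\phi(q)^{-4}\sideset{}{^*}\sum_{a\bmod q}C(q,a)^4e_q(-an).
\]

It remains to bound the main term from below. We have
\[
\int_0^vD(u)\,du=\tfrac12\operatorname{sgn}v+O\big((1+B|v|)^{-1}\big).
\]
So for $\frac32P^3\le m\le4P^3$, an integration by parts gives
\[
\int_P^{2P}D(t^3-m)\,dt=\frac13\int_{P^3}^{8P^3}D(u-m)u^{-2/3}\,du=\frac13m^{-2/3}+O\big(LB^{-1}P^{-5}\big).
\]
Since $BP^3>P^{1/3}$, it follows that $\mathfrak J_0\asymp Y$.

The function $\mathfrak a$ is multiplicative. By Lemma \ref{complete}(iii), it vanishes at $p^l$ for $l\ge2$, except possibly at $9$. By \eqref{gauss}, the function $a\mapsto C(p,a)^4$ on the reduced residues is a linear combination of at most three characters, with coefficients $O(p^2)$. Hence $\mathfrak a(p)\ll p^{-3/2}(p,n)^{1/2}$, and therefore
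\[
\sum_{q>Q}|\mathfrak a(q)|\ll\tau(n)Q^{-1/2+\epsilon}\ll Q^{-1/3}.
\]
Put $l_p=p$ for $p\ne3$, and $l_3=9$. The factor at $p$ in the Euler product for $\sum_q\mathfrak a(q)$ is $l_p$ times the proportion of quadruples of reduced residues modulo $l_p$ whose cubes sum to $n$. For $p=2,3,7$ this is positive because $n\in\mathcal A_4$. For every other $p$ it is positive by the Cauchy--Davenport theorem: there are $p-1$ nonzero cubes if $p\equiv2\pmod3$, and $4(p-1)/3-3\ge p$ if $p\ge13$. Each factor thus has a positive lower bound depending only on $p$. Our estimate for $\mathfrak a(p)$ now gives
\[
\sum_{q=1}^\infty\mathfrak a(q)\gg\prod_{p\mid n,\ p>c}(1-c/p)\gg L^{-c}.
\]
Taking $A$ large in \eqref{asymp}, we obtain \eqref{majorbound}.

\subsection{The minor arcs}\label{minor}

The functions $g_i/\log(2P_i)$ are cubic sums. By Lemma \ref{primesum}, we may apply Proposition \ref{mean} to them with $\mathfrak B=\mathfrak m$ and $\xi\ll P^\epsilon Q^{-1}$. Since $Q^{-1/3}=P^{-1/600}$, we get
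\[
\int_{\mathfrak m}|\mathcal G(\alpha)|^2\,d\alpha\ll Y^2P^{3-1/648+\epsilon}.
\]
If $n\in\mathcal E_4$ and $n\sim2P^3$, then \eqref{vanish} and \eqref{majorbound} imply that
\[
\bigg|\int_{\mathfrak m}\mathcal G(\alpha)e(-n\alpha)\,d\alpha\bigg|\gg YL^{-c}.
\]
By Bessel's inequality, there are $O(P^{3-1/648+\epsilon})$ such $n$. Summing over dyadic ranges proves \eqref{four}.

\subsection{Five, six and seven cubes}\label{more}

\begin{proof}[Proof of Proposition \ref{growth}]
We may assume that $Z\ge1$. Let $I$ be the number of solutions of
\[
n-p^3=m-p'^3,\qquad n,m\in\mathcal Z,\quad p,p'\in\mathcal P.
\]
By Cauchy's inequality,
\begin{equation}\label{cauchy}
Z^2X^{2-\epsilon}\ll EI.
\end{equation}
There are $O(XZ)$ solutions with $p=p'$. In every other solution, $p$ and $p'$ are coprime. So, with $K(\alpha)=\sum_{n\in\mathcal Z}e(n\alpha)$, orthogonality gives
\[
I\le O(XZ)+\int_0^1F(\alpha)|K(\alpha)|^2\,d\alpha.
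\]
We bound $F$ by Lemma \ref{coprime}, and then $\Psi$ by Lemma \ref{prune}. This yields
\[
I\ll X^{3/2+\epsilon}Z+X^{2+\epsilon}\sum_{\substack{n,m\in\mathcal Z\\|n-m|\le X^3}}\psi(n-m)\ll X^\epsilon\big(X^{3/2}Z+X^{-1}Z^2\big).
\]
Together with \eqref{cauchy}, this proves \eqref{growth1}.

For \eqref{growth2} we follow Davenport. Let $\nu(h,m)$ be the number of $x\sim X$ with $m+\Delta_h(x)\in\mathcal Z$, and put
\[
I_1=\sum_{1\le h\le X}\sum_{m\in\mathcal Z}\nu(h,m).
\]
Then $I\ll XZ+I_1$, and $I_1^2\le XZ\sum_{h,m}\nu(h,m)^2$. The last sum counts the quadruples $(h,m,x,y)$ for which $n_1=m+\Delta_h(x)$ and $n_2=m+\Delta_h(y)$ both lie in $\mathcal Z$. Those with $x=y$ contribute $I_1$. If $x\ne y$, then by \eqref{second} and the divisor bound, each pair $(n_1,n_2)$ arises from $O(X^\epsilon)$ quadruples. Hence $I_1^2\ll XZ(I_1+X^\epsilon Z^2)$, and so
\[
I\ll XZ+X^{1/2+\epsilon}Z^{3/2}.
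\]
Now \eqref{growth2} follows from \eqref{cauchy}.
\end{proof}

Suppose that $E_s(N)\ll N^{\theta+\epsilon}$ for some $s\ge4$ and some $0<\theta<1$. Let $N$ be large, and put $X=(N/16)^{1/3}$. Fix a residue class modulo $126$ that meets $\mathcal A_{s+1}$, and let $\mathcal Z$ be the set of $n\in\mathcal E_{s+1}\cap(N,2N]$ in this class. By the definition of $\mathcal A_{s+1}$, there is an integer $b$ coprime to $126$ with the following property: if $p\sim X$ and $p\equiv b\pmod{126}$, then $n-p^3\in\mathcal A_s$ for all $n\in\mathcal Z$. Let $\mathcal P$ be the set of these primes. Every number $n-p^3$ with $n\in\mathcal Z$ and $p\in\mathcal P$ lies in $\mathcal E_s\cap[1,2N]$. So, in the notation of Proposition \ref{growth}, we have $E\ll N^{\theta+\epsilon}$.

Since $\theta<1$, the minimum in \eqref{growth1} must be $X^{1/2}Z$. Summing over the residue classes, we obtain from \eqref{growth1} and \eqref{growth2} the two bounds
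\begin{align}
|\mathcal E_{s+1}\cap(N,2N]|&\ll N^{\theta-1/6+\epsilon},\label{step1}\\
|\mathcal E_{s+1}\cap(N,2N]|&\ll N^{\theta-1/3+\epsilon}+N^{2\theta-1+\epsilon}.\label{step2}
\end{align}
Starting from \eqref{four}, we apply \eqref{step1} once and then \eqref{step2} twice, summing over dyadic ranges each time. This gives
\[
E_5(N)\ll N^{5/6-\delta_0+\epsilon},\qquad E_6(N)\ll N^{2/3-2\delta_0+\epsilon},\qquad E_7(N)\ll N^{1/3-2\delta_0+\epsilon}.
\]
As $\delta_0>\delta$, Theorem \ref{main} follows. A third application of \eqref{step2} shows that $\mathcal E_8\cap(N,2N]$ is empty for large $N$, in agreement with \cite{DLLSZ}.

\end{document}
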